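\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\bO}{\mathbb O}
\newcommand{\bF}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
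\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pv}{p.v.}

\title{Affine Springer Fibers and Shalika Germs\\ of Symplectic and Orthogonal Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a closed formula for all Shalika germs of symplectic and orthogonal Lie algebras over a $p$-adic field. Each germ is the integral of an explicit product of Hilbert symbols and valuations over a space of Gelfand--Tsetlin patterns of polynomials. There is no restriction on the nilpotent orbit, on the ramification of the semisimple element, or on $p$. In large characteristic, the formula expresses the number of points of symplectic and orthogonal affine Springer fibers, including the elliptic ones, in terms of these integrals.
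\end{abstract}

\section{Introduction}

This paper concerns the relation between affine Springer fibers and Slodowy slices in types B, C and D. Boixeda Alvarez and Hoang \cite{BAH} describe attracting loci in the affine Springer fiber of $\ga$ by means of Slodowy varieties. Their construction uses a split torus centralizing $\ga$, so it leaves the elliptic case open. They treat a two-row elliptic family in type C by a direct computation, which produces an affine paving. No paving exists in general: Bernstein and Kazhdan found an elliptic curve in an affine Springer fiber of $Sp_6$ \cite[Appendix]{KL}.

Over a finite field, the number of points of an affine Springer fiber depends on $\ga$ through the Shalika germs $\Gamma_\bO(\ga)$ \cite{Sha}. These are regularized volumes of the intersections of the orbit of $\ga$ with the Slodowy slices. Computing them is an old problem of $p$-adic harmonic analysis. The regular germs were found by Shelstad \cite{She}. Langlands' method of principal value integrals \cite{Lan,LS} was carried out for the subregular germs by Hales \cite{Ha1}, who showed that they involve hyperelliptic curves \cite{Ha2}. For tamely ramified elements of $GL_n$, all germs are known by work of Waldspurger \cite{W89} and Kivinen--Tsai \cite{KT}. Tsai computed the two-row germs of ramified unitary groups at certain elements of half-integral depth \cite{Ts1}. For large $p$ he also gave a recursion reducing germs to point counts on varieties of Hessenberg type \cite{Ts2}. We know of no earlier closed formula for a general nilpotent orbit of a symplectic or orthogonal group.

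\medskip
\noindent\textbf{Main result.}
We give such a formula (Theorem~\ref{main}). It writes $\Gamma_\bO(\ga)$ as an integral over chains of polynomials in one variable. The chain starts with the characteristic polynomial of $\ga$, and the successive drops in degree are read from the rows of $\bO$. The integrand is a product of Hilbert symbols and valuations, each involving three consecutive polynomials. The dimension of the integral is that of the finite Springer fiber of $\bO$.

\subsection{Notation}

Let $F$ be a nonarchimedean local field with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\bF_q$. Fix an additive character $\psi$ with conductor $\cO$. Finite extensions of $F$ carry the Haar measures that are self-dual for $\psi\circ\Tr$. We write $\cS(\cdot)$ for locally constant functions of compact support.

Let $V$ be an $F$-vector space with a nondegenerate bilinear form such that $\pair{v,w}=\ep\pair{w,v}$, where $\ep=\pm1$. Let $G$ be its full isometry group and $\fg$ its Lie algebra. Either $F$ has characteristic $0$, with arbitrary residue characteristic, or its characteristic is sufficiently large compared with $\dim V$.

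The form $\tr(XY)$ makes each adjoint orbit $\bO$ a symplectic manifold. Let $\mu_\bO$ be its Liouville measure, and write $\mu_\ga$ for the orbit of $\ga$. Call $\ga$ \emph{generic} if its characteristic polynomial $P_\ga$ is separable, and \emph{integral} if $P_\ga\in\cO[x]$. For $\bO$ nilpotent, put $d_\bO=\frac12(\dim\fg-\operatorname{rk}\fg-\dim\bO)$. The Shalika germs are characterized by
\begin{equation}\label{germs}
\mu_\ga(f)=\sum_{\bO\text{ nilpotent}}\Gamma_\bO(\ga)\,\mu_\bO(f),\qquad
\Gamma_\bO(t^2\ga)=|t|^{2d_\bO}\,\Gamma_\bO(\ga).
\end{equation}
The first identity holds for each $f\in\cS(\fg)$ once the eigenvalues of $\ga$ are small enough. The germs are locally constant on the regular semisimple set, so it suffices to know them at generic elements.

Besides the theory of Slodowy slices, we use \eqref{germs}, the convergence of $\mu_\bO(f)$ \cite{Rao}, and the local integrability of $|D|^{-1/2-\eta}$ for small $\eta>0$, where $D$ is the Weyl discriminant. See \cite{HC,Kot}, and \cite{McN,CGH} for large characteristic. The hypothesis on $F$ enters only through these facts.

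\subsection{The main theorem}

Let $P$ be a monic separable polynomial that is even or odd. Write $P(x)=x^\delta p(x^2)$ with $\delta\in\{0,1\}$, and let $\dot P$ be its derivative. On such polynomials of a given degree we use the measure
\[
dP:=|p(0)\Disc p|^{-1/2}\,dp,
\]
where $dp$ is Haar measure on the coefficients of $p$, giving volume $1$ to the integral ones.

The algebra $F[x]/(P)$ has the involution $\bar x=-x$. A \emph{place} of $P$ is a minimal direct factor $l$ stable under this involution. We always write $k\subset l$ for the fixed field, and $\Nm z=z\bar z$. A place is \emph{nonsplit} if $l$ is a quadratic field extension of $k$, and \emph{split} if $l=k\times k$. If $P$ is odd, there is also the \emph{zero place} $l=k=F$. For $\xi\in k^\times$ set
\begin{equation}\label{weight}
\omega_l(\xi):=
\begin{cases}
\dfrac{\vol(\cO_l^\times)}{\vol(\Nm\cO_l^\times)}\cdot\dfrac{1+(x^2,\xi)_k}{2}&l\text{ nonsplit},\\[12pt]
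\vol(\cO_k^\times)\Bigl(\val_k\xi+2\mathfrak d_k+1-\dfrac{2}{q_k-1}\Bigr)&l\text{ split},\\[8pt]
\#\{z\in F\mid z^2=\xi\}&l\text{ the zero place}.
\end{cases}
\end{equation}
Here $(\ ,\ )_k$ is the Hilbert symbol, $q_k$ is the size of the residue field of $k$, and $\mathfrak d_k$ is the exponent of the different of $k/F$. For a unit $\xi=\bar\xi$ of $F[x]/(P)$, let $\omega_P(\xi)$ be the product of the $\omega_l(\xi)$ over all places of $P$.

Next we encode nilpotent orbits. For $r\geqslant1$ with $(-1)^{r-1}=\ep$, and $a\in F^\times$, the \emph{block} $[r,a]$ is an $r$-dimensional space with a skew-adjoint nilpotent $e$ and a cyclic vector $u$ such that $\pair{u,e^ju}=a\delta_{j,r-1}$. Every nilpotent element of $\fg$ is an orthogonal sum of such blocks and of \emph{hyperbolic blocks}. These have Jordan type $(m,m)$ with $(-1)^m=\ep$, and are determined up to isometry by $m$ \cite[IV.2]{SS}. Given $\bO$, choose such a decomposition and list its blocks in weakly decreasing order of Jordan size. Replace each hyperbolic block by the two letters $[m-1,1][m+1,1]$. The result
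\[
[r_1,a_1][r_2,a_2]\cdots[r_s,a_s]
\]
is called a \emph{word} of $\bO$. The value $r_i=0$ can occur. Let $b$ be the number of hyperbolic blocks.

A \emph{pattern} for $\ga$ is a sequence $P_0=P_\ga,P_1,\dots,P_s=1$ of monic, even or odd polynomials with $\deg P_i=r_{i+1}+\dots+r_s$. Outside a null set, the $P_i$ are separable and consecutive ones are coprime. Finally, for a polynomial $R$, put $\one_\ga(R)=1$ if
\[
\pair{v,(x-\ga)^{-1}v}-R(x)/P_\ga(x)
\]
is a polynomial for some $v\in V$, and $\one_\ga(R)=0$ otherwise. By Section~2.1, this is one norm condition at each place of $P_\ga$.

\begin{thm}\label{main}
For every nilpotent orbit $\bO\subset\fg$, every word of $\bO$, and every generic $\ga\in\fg$,
\begin{equation}\label{formula}
\Gamma_\bO(\ga)=2^{-b}\pv\int\one_\ga(a_1P_1)\prod_{i=1}^{s-1}\omega_{P_i}(\xi_i)\,dP_i,
\qquad
\xi_i:=\frac{a_{i+1}}{a_i}\,\frac{P_{i-1}P_{i+1}}{\dot P_i^{\,2}},
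\end{equation}
where the integral runs over the patterns for $\ga$.

More precisely, let $I_N$ be the integral over the patterns in which all roots of $P_1,\dots,P_{s-1}$ have absolute value at most $q^{2N}$. It converges absolutely. For large $N$ we have $I_N=c_0+\sum_{j=1}^{d_\bO}c_j(N)q^{2jN}$ with polynomials $c_j$, and the principal value is the constant $c_0$.
\end{thm}

The dimension of the integral is $d_\bO$. For a regular orbit there is nothing to integrate, and we recover the known criterion for a regular germ to be nonzero \cite{She}. Since $G$ is the full isometry group, for a very even orbit of $\mathfrak{so}_{2n}$ the theorem computes the sum of the germs of its two $SO_{2n}$-orbits, and does not separate them.

\subsection{Applications}

\begin{enumerate}
\item In large characteristic, the number of points of a symplectic or orthogonal affine Springer fiber with generic topologically nilpotent $\ga$ is, up to a volume factor, a linear combination of the integrals \eqref{formula}. The coefficients do not depend on $\ga$ (Corollary~\ref{count}).
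\item For the two-row orbits of $\mathfrak{sp}_{2n}$ that occur as reduction types in \cite[Section 5.5]{BAH}, the germ is an integral over a single polynomial.
\item The subregular case can be evaluated by hand, and shows how the curves of Bernstein--Kazhdan and Hales arise (Example~\ref{subregular}).
\end{enumerate}
These are discussed in Section~6.

\subsection{Summary of the proof}

The model is the Gelfand--Tsetlin system of a compact orthogonal group \cite{GS}, which identifies the volume of an orbit with the volume of a polytope. Over $F$, interlacing inequalities become norm conditions. For Selberg integrals over spaces of $p$-adic polynomials, see \cite{FZ}. The new difficulty is that the tori in the fibers can be noncompact, and this is the source of the valuations in \eqref{weight}. We use induction on the length of the word.

\begin{enumerate}
\item \textbf{Step 1.} In Section~3 we remove the first letter, using the Slodowy slice to an orbit of hook type. This is the geometry underlying Bessel and Fourier--Jacobi models \cite{GGP}. An orbital integral becomes an integral over a smaller Lie algebra against a product of Bessel functions. As the test function on the slice spreads out, these are replaced by their germs \eqref{weight}.
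\item \textbf{Step 2.} The valuations force us to run the induction for orbital integrals weighted by an auxiliary vector. In Section~4 we prove that these satisfy a finiteness theorem of Howe's type \cite{Howe}. We compare the weights with volumes of polytopes, following the idea of Arthur's $(G,M)$-families \cite{Art}. Arthur's own weighted integrals on Lie algebras are studied in \cite{W95b}.
\item \textbf{Step 3.} In Section~5, finiteness shows that the limit in Step~1 is again a weighted orbital integral of a test function. Its germ expansion then gives \eqref{formula}.
\end{enumerate}
Two technical lemmas are proved in the appendices.

\section{Generic elements and Bessel functions}

\subsection{Residues}

Let $X\in\fg$ be generic with characteristic polynomial $P$. Then $V$ is free of rank one over $F[x]/(P)$. So $V$ is the orthogonal sum of subspaces $V_l\cong l$ indexed by the places of $P$. On $V_l$ the form is $\Tr_{l/F}(\theta_l\bar vw)$, with $\bar\theta_l=\ep\theta_l$. Put
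\[
M_{X,v}(x):=\pair{v,(x-X)^{-1}v},\qquad \rho_l(X,v):=\theta_l\bar v_lv_l\in l .
\]
The residues of $M_{X,v}$ are the conjugates of the $\rho_l(X,v)$. The classes of the $\theta_l$ modulo norms determine the pair $(V,X)$ up to isometry. Hence, for $R$ prime to $P$, we have $\one_X(R)=1$ if and only if $R/\dot P\in\theta_l\Nm l^\times$ at every place. At most one orbit with characteristic polynomial $P$ has this property.

The centralizer of $X$ is $T_X=\prod_l l^1$, where $l^1=\ker\Nm$. Let $d^1\tau$ be the quotient measure on $l^1$ defined by $\Nm:l\to k$. At the zero place we use counting measure. The Lie algebra $\ft_X$ is the product of the spaces $l^-=\{\bar z=-z\}$. Let $dH$ be its self-dual measure for the trace form, and $d\tau$ the corresponding Haar measure on $T_X$. With $n=\dim\ft_X$, we have
\begin{equation}\label{measures}
dH=|2|^{-n/2}\,dP,\qquad d\tau=|2|^{n/2}\prod_l d^1\tau_l .
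\end{equation}
Indeed, let $dy$ be the self-dual measure on $F[y]/(p)$, so that $dp=|\Disc p|^{1/2}dy$. The form $\Tr_{l/F}$ restricts to $2\Tr_{k/F}$ on $k$. Hence the substitution $y=H^2$ gives $|2|^{n/2}dy=|2|^n|p(0)|^{1/2}dH$. The second identity follows in the same way, since the derivative of $\Nm$ at $1$ is $2$ on $k$ and $0$ on $l^-$.

By \eqref{measures}, $dP$ is the image of Haar measures on finitely many vector spaces. We will use repeatedly that all powers of the valuation of a nonzero polynomial are locally integrable. In particular, the integrals $I_N$ converge absolutely.

\subsection{Bessel functions}

For a place $l$ and $\xi\in k^\times$, put
\[
\cK_l(\xi):=\int_{l^1}\psi(\Tr_{l/F}(z\tau))\,d^1\tau\quad\text{if }\xi=\Nm z,
\]
and $\cK_l(\xi):=0$ if $\xi$ is not a norm. At a split place $l^1\cong k^\times$, and we take the limit of the integrals over $|\val_k\tau|\leqslant M$.

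\begin{lem}\label{bessel}
There is a constant $C$, depending only on $F$ and $\dim V$, with the following properties.
\begin{enumerate}
\item $\cK_l(\xi)$, its truncations, and $\omega_l(\xi)$ are bounded by $C(1+|\val_k\xi|)$.
\item $\cK_l(\xi)=\omega_l(\xi)$ if $\val_k\xi\geqslant C$.
\end{enumerate}
\end{lem}

\begin{proof}
Only finitely many $l$ occur up to isomorphism. If $l$ is not split, then $l^1$ is compact and $\omega_l$ equals $\vol(l^1)$ on norms and $0$ elsewhere. Both claims follow.

If $l$ is split, then $\cK_l(\xi)$ is the sum over $j$ of the integrals of $\psi(\Tr_{k/F}(z+\xi/z))\,dz/|z|$ over $\val_kz=j$. A term vanishes if one of $z$ and $\xi/z$ is large and strictly larger than the other. This gives (1). For small $\xi$, each $j$ with $-\mathfrak d_k\leqslant j\leqslant\val_k\xi+\mathfrak d_k$ contributes $\vol(\cO_k^\times)$. The two adjacent values of $j$ contribute $-\vol(\cO_k^\times)/(q_k-1)$ each, and the others contribute $0$.
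\end{proof}

\section{Slodowy slices of hook type}

Fix a word of $\bO$ with first letter $[r,a]$. The remaining letters form a word of a nilpotent orbit $\bO'$ for a space $V'$, with group $G'$ and Lie algebra $\fg'$. Let $\la$ and $\la'$ be the Jordan types of $\bO$ and $\bO'$. There are two cases.
\begin{itemize}
\item \textbf{Case I.} $[r,a]$ is a block of $\bO$. All parts of $\la'$ are at most $r$.
\item \textbf{Case II.} $[r,a]=[r,1]$ comes from a hyperbolic block. Then $\bO'$ has one block $[r+2,1]$, and its other parts are at most $r+1$.
\end{itemize}
Let $(U,e,u)$ be the block $[r,a]$, with $U=0$ if $r=0$. In both cases $V\cong U\perp V'$, since the sum of the spaces $[r,1]$ and $[r+2,1]$ is hyperbolic.

\subsection{Coordinates}

For $v,w\in V$, define $v\wedge w\in\fg$ by $z\mapsto\pair{w,z}v-\ep\pair{v,z}w$. Let $r\geqslant1$. Complete $e$ to an $\mathfrak{sl}_2$-triple in $\fg(U)$ for which $u$ is a lowest weight vector, and let $e+\fs\subset\fg(U)$ be the Kostant slice. The Slodowy slice to $e$ in $\fg$ is
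\[
S=\{X=\alpha+u\wedge w+X'\mid\alpha\in e+\fs,\ w\in V',\ X'\in\fg'\}.
\]
By Kostant's theorem, $\alpha\mapsto P_\alpha$ identifies $e+\fs$ with the monic, even or odd polynomials of degree $r$.

If $r=0$, then $V'=V$ is symplectic. We put $S=V'\times\fg'$. To $(w,X')\in S$ we attach $X=X'+a\pair{w,\cdot}w$, the vector $u=aw$, and $P_\alpha=1$.

In all cases $G\times S\to\fg$ is a submersion. Write $P$ and $P'$ for the characteristic polynomials of $X$ and $X'$.

\begin{lem}\label{algebra}
We have $P=P'\cdot(P_\alpha+\ep aM_{X',w})$, and $M_{X,u}-aP'/P$ is a polynomial.
\end{lem}

\begin{proof}
Let $r\geqslant1$. Since $\fs$ lowers weights, $\pair{u,\alpha^ju}=a\delta_{j,r-1}$ for $j<r$. Hence $M_{\alpha,u}=a/P_\alpha$. The formulas for the determinant and the inverse of a rank two perturbation give
\[
P=P_\alpha P'\,(1+\ep M_{\alpha,u}M_{X',w}),\qquad M_{X,u}=\frac{M_{\alpha,u}}{1+\ep M_{\alpha,u}M_{X',w}}=\frac{aP'}{P}.
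\]
For $r=0$, the rank one formulas give $P=P'(1-aM_{X',w})$ and $M_{X,aw}=aP'/P-a$.
\end{proof}

Fix a generic $X'$, and a monic, even or odd $P$ of degree $\dim V$ that is prime to $P'$. By the lemma, the points of $S$ over $(P,X')$ are given by two conditions: $P_\alpha$ is the quotient in the division of $P$ by $P'$, and
\begin{equation}\label{fiber}
\rho_l(X',w)=\frac{\ep P}{a\dot P'}\qquad\text{at every place $l$ of $P'$.}
\end{equation}
So they form a $T_{X'}$-torsor, or the empty set. If $P=P_\ga$ with $\ga$ generic, such a point is conjugate to $\ga$ if and only if $\one_\ga(aP')=1$.

\subsection{Liouville measures}

For an orbit $\bO_1\subset\fg$, let $S_{\bO_1}$ be its preimage in $S$. For $r\geqslant1$ this is a symplectic submanifold of $\bO_1$ \cite[Section 3]{GG}. For $r=0$ it is $\bO_1\times V$, where we scale the symplectic form of $V$ so that its moment map is $-a\pair{w,\cdot}w$. In both cases $X'$ is the moment map for the action of $G'$. Integrals over $S_{\bO_1}$ are taken with the Liouville measure.

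\begin{lem}\label{liouville}
\begin{enumerate}
\item The generalized function $\mu_{\bO_1}/dX$ pulls back to $S$ as the Liouville measure of $S_{\bO_1}$ divided by a Haar measure $dS$ on $S$. The measure $dS$ does not depend on $\bO_1$.
\item For generic $\ga$ and an integrable function $\beta$ on $S_\ga$,
\[
\int_{S_\ga}\beta=\int\one_\ga(aP')\sum_{\ga'}\int\Bigl(\int_{T_{X'}}\beta(\alpha,\tau w,X')\,d^1\tau\Bigr)d\mu_{\ga'}(X')\,dP'.
\]
Here $\ga'$ runs over the orbits in $\fg'$ with characteristic polynomial $P'$, and $(\alpha,w,X')$ is any point over $(P_\ga,X')$. The inner integral is $0$ if there is no such point.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is clear for $r=0$. For $r\geqslant1$, let $C\subset\fg$ be the annihilator of the tangent space of $S$. For $X\in S$, the form $\tr(X[\cdot,\cdot])$ is nondegenerate on $C$, and the tangent space to the orbit is the orthogonal sum of $[C,X]$ and $T_XS_{\bO_1}$ \cite{GG}. So the two measures differ by the absolute value of the Pfaffian of this form on $C$. The Pfaffian is a polynomial on the affine space $S$ with no zeros over $\bar F$. Hence it is constant.

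(2) Over $\bar F$, the group $G'$ is transitive on the irreducible components of $S_\ga$. For $r\geqslant1$ this is because the fibers of the adjoint quotient on $S$ are irreducible \cite[Theorem 5.4]{Pre}, and $-1\in G'$ changes the sign of the Pfaffian when $V$ is even orthogonal. By \eqref{fiber}, the open set where $P'$ is separable and prime to $P_\ga$ is nonempty over $\bar F$. So its complement has measure zero.

On this open set, the fibers of the moment map are torsors under the centralizers. Locally, the preimage of $\ft_{X'}$ is therefore a symplectic manifold with action-angle coordinates $(H,\tau)$. Its symplectic orthogonal is identified with the tangent space to the orbit of $X'$. The Liouville measure is thus $d\tau\,d\mu_{\ga'}\,dH$. Now apply \eqref{measures}.
\end{proof}

\subsection{Nilpotent orbits in the slice}

Let $\Omega_\la\subset\fg$ be the set of $X$ that are conjugate over $\bar F$ into a Slodowy slice of type $\la$. It is Zariski open, and stable under conjugation and scaling. It contains a nilpotent element if and only if the type of that element dominates $\la$.

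\begin{lem}\label{nilpotent}
Consider a point of $S$ with $X'\in\Omega_{\la'}$.
\begin{enumerate}
\item We have $X\in\Omega_\la$.
\item If $X$ is nilpotent of type $\la$, then $X'$ is nilpotent of type $\la'$.
\item Over each $X'$ of type $\la'$, at most two points of $S$ have $X$ nilpotent of type $\la$. If $X'\in\bO'$, there is one such point in Case~I, there are two in Case~II, and they all have $X\in\bO$.
\end{enumerate}
Moreover, $d_\bO=d_{\bO'}+\lfloor\dim V'/2\rfloor$.
\end{lem}

\begin{proof}
The codimension of an orbit of type $\la$ is $\frac12\bigl(\sum_{i,j}\min(\la_i,\la_j)-\ep\,\#\{i\mid\la_i\text{ odd}\}\bigr)$. In both cases this gives
\begin{equation}\label{codim}
\operatorname{codim}\bO=\operatorname{codim}\bO'+\dim V'+\lfloor r/2\rfloor,
\end{equation}
and the last assertion follows.

Fix $e'\in\bO'$ and an $\mathfrak{sl}_2$-triple adapted to its blocks, with Slodowy slice $S'$. Work over $\bar F$. After conjugating by $G'$ we may assume that our point lies in $\Sigma:=\{X'\in S'\}\subset S$. The map $G\times\Sigma\to\fg$ is a submersion, and $\dim\Sigma=\operatorname{codim}\bO$ by \eqref{codim}. So only finitely many points of $\Sigma$ are nilpotent of type $\la$.

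The sum of the two triples defines a Kazhdan action of $\mathbb G_m$ on $\Sigma$, which changes $X$ only by conjugation and scaling. It contracts $\alpha$ to $e$ and $X'$ to $e'$. On a component of $w$ of $\mathfrak{sl}_2$-weight $j$ it has weight $r+1-j$. The finitely many points of type $\la$ must be fixed.

In Case~I all weights are positive. So $\Sigma$ contracts to the single point $e+e'\in\bO$, and the claims follow because $\Omega_\la$ is open.

In Case~II, let $u'$ be the cyclic vector of the block $U'=[r+2,1]$, and put $z=e'^{\,r+1}u'$. Then $\Sigma$ contracts to the line $\alpha=e$, $X'=e'$, $w=cz$. The corresponding element $X_c$ raises weights by $2$, and agrees with $e'$ on the orthogonal complement of $U\perp U'$. The space $U\perp U'$ is generated under $X_c$ by $u$ and $u'$ if $r\geqslant1$, and has dimension $2$ if $r=0$. So $X_c$ has at most two Jordan blocks there. By weights, $X_c^{r+1}$ kills all weight vectors of $U\perp U'$ other than multiples of $u'$. A direct computation gives
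\[
X_c^{r+1}u'=(1-c^2)z .
\]
Hence the type of $X_c$ on $U\perp U'$ always dominates $(r+1,r+1)$, with equality exactly for $c=\pm1$. These two points are rational and lie in $\bO$. The claims follow as in Case~I.
\end{proof}

\subsection{Spreading out test functions}

For a lattice $\Lambda\subset\fg$, let $\cS_\Lambda\subset\cS(\fg\times V)$ consist of the functions invariant under translation by $\Lambda$ in the first variable. Call a function $H(X,v)$ \emph{admissible} if it is $G$-invariant and $H(X,R(X)v)=H(X,v)$ for all $R\in1+\varpi\cO[x]$.

\begin{lem}\label{uniform}
Let $\beta\in\cS(V'\times\fg')$, and put $\beta_t(\alpha,w,X')=\beta(w/t,X')$. There are a lattice $\Lambda\subset\fg$, an unbounded set of $t\in\varpi^{\mathbb Z}$, and functions $\Phi_t\in\cS_\Lambda$ such that
\[
\int_{\bO_1\times V}\Phi_t\,H\,d\mu_{\bO_1}dv=\int_{S_{\bO_1}}\beta_t\,H(X,u)
\]
for every integral orbit $\bO_1$ and every locally integrable admissible $H$ on $\bO_1\times V$. If $\Phi_t(X,v)\neq0$, then $X$ is conjugate to the image of a point in the support of $\beta_t$.
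\end{lem}

The point is that $\Lambda$ does not depend on $t$. The proof is in Appendix~A.

\section{Finiteness of weighted orbital integrals}

Let $\ga$ be generic and integral, and let $A$ be a set of split places of $P_\ga$. At a split place the two components of $\rho_l$ agree up to sign, so $\val_k\rho_l$ is defined. For $\Phi\in\cS(\fg\times V)$, put
\[
J_\Phi(\ga,A):=\iint\Phi(X,v)\prod_{l\in A}\val_k\rho_l(X,v)\,dv\,d\mu_\ga(X).
\]
The weight is admissible and locally integrable.

\begin{thm}\label{finite}
For every lattice $\Lambda$, the functions $J_\Phi$ with $\Phi\in\cS_\Lambda$ form a finite-dimensional space.
\end{thm}

Nothing is assumed about the support or the level of $\Phi$ in the variable $v$. So Howe's argument does not apply directly. We will show that, modulo terms coming from Levi subgroups, $J_\Phi$ depends only on $\int\Phi\,dv$.

\subsection{An identity of volumes}

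Let $A$ be a finite set. A \emph{signed subset} $B$ is a nonempty subset with a sign attached to each element. For $y\in\mathbb R^A$, let $y(B)=\sum_{l\in B}\pm y_l$. Consider polytopes $\{y\mid y(B)\leqslant h_B\}$ with support numbers $h_B$, whose normal fan is refined by the Coxeter fan of type B. Their volume is a polynomial $\Vol_A(h)$ \cite[Section 5.1]{Sch}. It is invariant under $h_B\mapsto h_B+y(B)$. We put $\Vol_\varnothing=1$.

\begin{lem}\label{volume}
Let $\nu_l^\pm$ and $h_B$ be real numbers, and put $\nu_B=\sum_{l\in B}\nu_l^\pm$, with the signs of $B$. Then
\[
\prod_{l\in A}(\nu_l^++\nu_l^-)=\Vol_A(h)+\sum_B\int_0^{\nu_B-h_B}\frac{(\nu_B-h_B-c)^{|B|-1}}{(|B|-1)!}\,
\Vol_{A\setminus B}\bigl((h_{B\cup C}-h_B-c)_C\bigr)\,dc .
\]
\end{lem}

\begin{proof}
The $\nu_B$ are the support numbers of a box, so the left side is $\Vol_A(\nu)$. The derivative $\partial\Vol_A/\partial h_B$ is the normalized volume of the facet $y(B)=h_B$. This facet is the product of
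\[
\{y\in\mathbb R^B\mid y(B)=h_B,\ y(B')\leqslant h_{B'}\text{ for }B'\subsetneq B\}
\]
with the polytope in $\mathbb R^{A\setminus B}$ whose support numbers are $h_{B\cup C}-h_B$. If $h_{B'}=\nu_{B'}$ for all $B'\subsetneq B$, the first factor is a simplex of volume $(\nu_B-h_B)^{|B|-1}/(|B|-1)!$. These are polynomial identities, so they hold for all values of the variables. Now move each $h_B$ to $\nu_B$, one at a time in increasing order of $|B|$, and integrate the derivative.
\end{proof}

\subsection{Descent}

Let $H$ be either $GL(W)$, with a lattice $L\subset W$, or $G$, with a maximal lattice $L\subset V$. Let $K$ be the stabilizer of $L$, and $\|\cdot\|$ the operator norm on $\fh=\Lie H$. In the second case $L$ is adapted to a Witt decomposition, and $K$ is transitive on the isotropic flags of each type \cite{Sat}. From now on $\Lambda$ is a ball for $\|\cdot\|$, which is no loss of generality.

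\begin{lem}\label{descent}
There is a constant $R_0$ with the following property. Let $X\in\fh$ be integral with $\|X\|>R_0$. Then there are $k_1,\dots,k_m\in K$ and $g\in H$ such that $g\cdot\sum_ik_i\cdot\one_{X+\Lambda}$ is $\Lambda$-invariant and supported in $\{\|\cdot\|<\|X\|\}$. If $H=GL(W)$, the $k_i$ can be chosen to fix any given $\eta\in W^*$.
\end{lem}

Apart from the last sentence, this is the descent step in the proof of Howe's theorem \cite{Howe}. We prove it in Appendix~B.

For $Y\in\mathfrak{gl}(W)$ and $\eta\in W^*$, put
\[
\Delta(Y,\eta):=\eta\wedge\eta Y\wedge\dots\wedge\eta Y^{\dim W-1}\in\det W^*.
\]
Its valuation is defined by means of $L$. For a separable monic $Q\in\cO[x]$ of degree $\dim W$, let $\mu_Q$ be an invariant measure on the corresponding orbit.

\begin{lem}\label{mirabolic}
Fix $n$. The functions $Q\mapsto\int f(Y)\,(\val\Delta(Y,\eta))^j\,d\mu_Q(Y)$ span a finite-dimensional space, as $f$ runs over the $\Lambda$-invariant test functions, $\eta$ over the nonzero linear forms, and $j$ over $0,\dots,n$.
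\end{lem}

\begin{proof}
The integrals converge, because $\Delta(gYg^{-1},\eta)=(\det g)^{-1}\Delta(Y,\eta g)$ and $g\mapsto\eta g$ is a submersion. Let $\cE(f,\eta)$ be the span of the $n+1$ functions attached to $(f,\eta)$. It is unchanged if we rescale $\eta$ or act by $GL(W)$ on both arguments, since this shifts $\val\Delta$ by a constant. The functions themselves are unchanged if we act on $f$ by an element of $K$ fixing $\eta$. They vanish if the support of $f$ contains no integral element.

By Lemma~\ref{descent} and induction on the norm, we may therefore assume that $f$ is supported in a fixed ball and that $\eta$ is primitive. Such $f$ form a finite-dimensional space. It is fixed pointwise by an open subgroup of $K$, and this subgroup has finitely many orbits on primitive forms.
\end{proof}

\subsection{Proof of Theorem~\ref{finite}}

Let $X$ be conjugate to $\ga$. For $l\in A$, the space $V_l$ is a sum of two $X$-stable isotropic subspaces $V_l^\pm$ in duality. Choose dual generators $\varepsilon_l^\pm$ of $\det V_l^\pm$. A signed subset $B$ of $A$ gives an $X$-stable isotropic subspace $W_B=\bigoplus_{l\in B}V_l^\pm$ and a generator $\varepsilon_B=\bigwedge\varepsilon_l^\pm$ of its determinant. Put $\eta=\pair{v,\cdot}$ and
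\[
\nu_l^\pm:=\val\bigl(\Delta(X|_{V_l^\pm},\eta)(\varepsilon_l^\pm)\bigr),\qquad h_B:=\val_L(\varepsilon_B).
\]
Up to additive constants that depend only on $\ga$, $l$ and $B$, we have
\begin{equation}\label{compare}
\nu_l^++\nu_l^-=(\log_qq_k)\val_k\rho_l(X,v),\qquad \nu_B-h_B=\val\Delta(X|_{W_B},\eta).
\end{equation}
For the first identity, both sides are $G$-invariant and change in the same way when $v$ is multiplied by a unit of $F[X]$. For the second, $\Delta$ is multiplicative in direct sums up to a resultant.

By the first identity, a fixed invertible linear transformation takes $J_\Phi$ to the integral $\widetilde J_\Phi$ with weight $\prod_{l\in A}(\nu_l^++\nu_l^-)$. For a $\Lambda$-invariant $f\in\cS(\fg)$ and $c\in\mathbb R$, we also define
\[
J^c_f(\ga,A):=\int f(X)\Vol_A\bigl((h_B-c)_B\bigr)\,d\mu_\ga(X).
\]
By translation invariance of $\Vol_A$, this does not depend on the choice of the $\varepsilon_l^\pm$. We prove by induction on $\dim V$ that the $\widetilde J_\Phi$ and the $J_f^c$ together span a finite-dimensional space. It suffices to take $\Phi=f\otimes\varphi$.

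\medskip
\noindent\textbf{Step 1.} We claim that there is a finite-dimensional space $\cE$ such that
\begin{equation}\label{congruence}
\widetilde J_{f\otimes\varphi}\equiv\Bigl(\int\varphi\Bigr)J^c_f\pmod{\cE}\qquad\text{for all }f,\varphi,c.
\end{equation}
Apply Lemma~\ref{volume} with $h_B-c$ in place of $h_B$. Use \eqref{compare}, and interpolate $\Vol_{A\setminus B}$ as a polynomial in the variable of integration. The difference of the two sides of \eqref{congruence} becomes a sum over $B$ of linear combinations of
\begin{equation}\label{induced}
\iint f(X)\varphi(v)\,\bigl(\val\Delta(X|_{W_B},\eta)\bigr)^j\,\Vol_{A\setminus B}\bigl((h_{B\cup C}-h_B-i)_C\bigr)\,dv\,d\mu_\ga(X),
\end{equation}
with $0\leqslant i,j\leqslant\dim V$. The coefficients are polynomials in $c$ of bounded degree, and otherwise depend only on $(\ga,A,B)$.

Let $W$ be the standard isotropic subspace of dimension $\dim W_B$, and $\fn$ the nilradical of its stabilizer. Let $Q$ be the characteristic polynomial of $\ga$ on $W_B$. Let $\ga_0$ be the induced orbit for $V_0=W^\perp/W$. The set of $X$ conjugate to $\ga$ with $W_B=W$ consists of the $Y+X_0+Z$, where $Y$ has characteristic polynomial $Q$, $X_0$ is conjugate to $\ga_0$, and $Z\in\fn$. By the Iwasawa decomposition, $\mu_\ga$ is the $K$-average of $d\mu_Q\,d\mu_{\ga_0}\,dZ$, up to a factor depending only on $(\ga,B)$.

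The numbers $h_{B\cup C}-h_B$ are the numbers $h_C$ for $X_0$ and the induced maximal lattice of $V_0$. So the weight in \eqref{induced} does not depend on $Z$. For $\kappa\in K$, the function
\[
(Y,X_0)\longmapsto\int_\fn f\bigl(\Ad(\kappa)(Y+X_0+Z)\bigr)\,dZ
\]
is invariant under a lattice that depends only on $\Lambda$. Fix $\kappa$, and fix $v$ with $\kappa^{-1}v\notin W^\perp$. The integral over $(Y,X_0,Z)$ is then a sum of products of a function of $Q$ as in Lemma~\ref{mirabolic} and a function $J^i_{f_0}(\ga_0,A\setminus B)$ for $V_0$. By that lemma and the induction hypothesis, it lies in a fixed finite-dimensional space of functions of $(Q,\ga_0,A\setminus B)$. The same holds after integrating over $\kappa$ and $v$. This proves \eqref{congruence}.

\medskip
\noindent\textbf{Step 2.} Let $[f]$ be the class of $J_f^0$ modulo $\cE$. For $g\in G$ we have $\widetilde J_{gf\otimes g\varphi}=\widetilde J_{f\otimes\varphi}$. So \eqref{congruence} shows that $[gf]=[f]$ whenever $f$ and $gf$ are both $\Lambda$-invariant. Also $[f]=0$ if the support of $f$ contains no integral element. By Lemma~\ref{descent} and induction on the norm, every class $[f]$ is the class of a $\Lambda$-invariant function supported in a fixed ball. These form a finite-dimensional space, and \eqref{congruence} finishes the induction. \qed

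\section{Proof of the main theorem}

\subsection{Integrals over patterns are orbital integrals}

Fix a word of $\bO$. Let $\mathbf m=(m_1,\dots,m_{s-1})\in\mathbb Z^{s-1}$, and let $(\ga,A)$ be as in Section~4. Put
\[
\Theta^{\mathbf m}(\ga,A):=\int\one_\ga(a_1P_1)\prod_{l\in A}\val_k\frac{a_1P_1}{\dot P_0}\;\prod_{i=1}^{s-1}\omega_{P_i}(\varpi^{2m_i}\xi_i)\,dP_i,
\]
where the integral runs over the patterns with coefficients in $\cO$. It converges absolutely. Only the factors at split places depend on $\mathbf m$, so $\Theta^{\mathbf m}$ is a polynomial in $\mathbf m$ of degree at most $d_\bO$.

\begin{pro}\label{realize}
For each $\mathbf m$ there is $\Phi\in\cS(\fg\times V)$ with the following properties.
\begin{enumerate}
\item If $\Phi(X,v)\neq0$, then $X$ is integral and lies in $\Omega_\la$.
\item The function $f=\int\Phi\,dv$ has $\mu_\bO(f)=2^b$, and $\mu_{\bO_1}(f)=0$ for all other orbits $\bO_1$ of type $\la$.
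\item $J_\Phi=\Theta^{\mathbf m}$.
\end{enumerate}
\end{pro}

\begin{proof}
We use induction on $s$, starting from the empty word and $V=0$. Keep the notation of Section~3, so that $a=a_1$. Let $\Phi'\in\cS(\fg'\times V')$ be given by the proposition for $\bO'$ and $(m_2,\dots,m_{s-1})$. Put
\[
\beta(w,X'):=\int\Phi'(X',v)\,\psi(\pair{v,w})\,dv .
\]
Then $\beta(0,\cdot)=f':=\int\Phi'\,dv$. Let $\Phi_t\in\cS_\Lambda$ be given by Lemma~\ref{uniform}, and put $f_t=\int\Phi_t\,dv$. By Lemma~\ref{nilpotent}(1), $\Phi_t$ is supported over $\Omega_\la$. We study the limit $|t|\to\infty$.

\medskip
\noindent\textbf{Step 1. Nilpotent integrals.}
Let $\bO_1$ have type $\la$. Then $\mu_{\bO_1}(f_t)=\int_{S_{\bO_1}}\beta(w/t,X')$. By Lemma~\ref{nilpotent}, the part of $S_{\bO_1}$ over $\Omega_{\la'}$ is a union of finite covers of orbits of type $\la'$. The covering map is the moment map, so it preserves Liouville measures locally. By dominated convergence, $\mu_{\bO_1}(f_t)$ tends to the sum of the $\mu_{\bO_1'}(f')$, each multiplied by the degree of the cover. Property (2) for $\Phi'$ and Lemma~\ref{nilpotent}(3) give
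\begin{equation}\label{limit1}
\lim\mu_{\bO_1}(f_t)=2^b\,\delta_{\bO_1,\bO}.
\end{equation}

\medskip
\noindent\textbf{Step 2. The Bessel kernel.}
Fix $(\ga,A)$, and put $P=P_\ga$ and
\[
E(P'):=\one_\ga(aP')\prod_{l\in A}\val_k(aP'/\dot P).
\]
By Lemma~\ref{algebra}, $\rho_l(X,u)=aP'/\dot P$. So Lemmas~\ref{uniform} and~\ref{liouville}(2) give
\[
J_{\Phi_t}(\ga,A)=\int E(P')\sum_{\ga'}\int\int_{T_{X'}}\beta(\tau w/t,X')\,d^1\tau\,d\mu_{\ga'}(X')\,dP'.
\]
We have $\pair{v,\tau w}=\sum_l\Tr(\theta_l\bar v_lw_l\tau_l)$, where $l$ now runs over the places of $P'$. By \eqref{fiber},
\[
\Nm(\theta_l\bar v_lw_l)=\ep\,\rho_l(X',v)\,\rho_l(X',w)=\frac{P\,\rho_l(X',v)}{a\dot P'}=:\xi_l(X',v).
\]
If \eqref{fiber} has no solution, then for almost all $v$ some $\xi_l(X',v)$ is not a norm. Inserting the definition of $\beta$, we obtain in all cases
\begin{equation}\label{exact}
J_{\Phi_t}(\ga,A)=\int E(P')\sum_{\ga'}\iint\Phi'(X',v)\prod_l\cK_l\bigl(t^{-2}\xi_l(X',v)\bigr)\,dv\,d\mu_{\ga'}(X')\,dP'.
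\end{equation}
The exchange of the integrals over $\tau$ and $v$ is justified by Lemma~\ref{bessel}(1).

Let $J_t^\circ(\ga,A)$ be the same expression with $\omega_l$ in place of $\cK_l$. We claim that
\begin{equation}\label{limit2}
J_{\Phi_t}(\ga,A)-J_t^\circ(\ga,A)\longrightarrow0 .
\end{equation}
Put $\ell(X',v)=1+\sum_l|\val_k\xi_l(X',v)|$. By Lemma~\ref{bessel}(2), the two integrands agree unless $|\val t|\leqslant C'\ell$, for some constant $C'$. So their difference tends to $0$ almost everywhere. By Lemma~\ref{bessel}(1), it is bounded by a constant times $|E\,\Phi'|\,\ell^{\dim V'}$, uniformly in $t$.

On the support of $\Phi'$, the values of $P$, $\dot P'$ and $\dot P'\rho_l$ at the roots of $P'$ are bounded. The product of each of them over all roots is a nonzero polynomial in $(X',v)$. Hence $\ell$ is at most a constant times $1+|\val\Pi|$, for a nonzero polynomial $\Pi$. Similarly, $E$ is bounded by a power of such a function. By Weyl's integration formula and \eqref{measures}, the measure $\sum_{\ga'}d\mu_{\ga'}\,dP'$ is a constant times $|D(X')|^{-1/2}dX'$. H\"older's inequality shows that our bound is integrable, and \eqref{limit2} follows by dominated convergence.

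\medskip
\noindent\textbf{Step 3. Identification of $J_t^\circ$.}
At a place that is not split, $\omega_l(t^{-2}\xi_l(X',v))$ depends only on the class of $\rho_l$ modulo norms, hence only on $\ga'$. At a split place it is an affine function of $\val_k\rho_l(X',v)$. So the inner double integral in $J_t^\circ$ is a linear combination of the $J_{\Phi'}(\ga',A')$.

Substitute property (3) for $\Phi'$, and write $P_1=P'$. This replaces $\rho_l(X',v)$ by $a_2P_2/\dot P_1$, and hence $\xi_l(X',v)$ by $\xi_1$. The inner integral becomes
\[
\int\one_{\ga'}(a_2P_2)\,\omega_{P_1}(t^{-2}\xi_1)\prod_{i=2}^{s-1}\omega_{P_i}(\varpi^{2m_i}\xi_i)\,dP_i .
\]
We claim that $\sum_{\ga'}\one_{\ga'}(a_2P_2)=1$ whenever the product over $i\geqslant2$ is nonzero. The sum is at most $1$ by Section~2.1. For existence, we construct by descending induction elements $\ga_i$, for the space of the last $s-i$ letters, with characteristic polynomial $P_i$ and $\one_{\ga_i}(a_{i+1}P_{i+1})=1$. The element $\ga_{s-1}$ lies in the Kostant slice. Suppose $\ga_i$ is given, with $i\geqslant2$. Since $\xi_i$ is a norm at every place, \eqref{fiber} is solvable for $(P_{i-1},\ga_i)$. Lemma~\ref{algebra} then provides $\ga_{i-1}$. We conclude that
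\begin{equation}\label{identify}
J_t^\circ=\Theta^{(-\val t,\,m_2,\dots,m_{s-1})}.
\end{equation}
For $s=1$ this is immediate, as $V'=0$ and there is no parameter.

\medskip
\noindent\textbf{Step 4. Removing the limit.}
Regard $\mathbf J_t=\bigl(J_{\Phi_t},(\mu_{\bO_1}(f_t))_{\bO_1}\bigr)$ as a function on the disjoint union of the pairs $(\ga,A)$ and the orbits of type $\la$. By Theorem~\ref{finite}, the $\mathbf J_t$ span a finite-dimensional space $\cE$. Put $\mathbf I(m_1)=\bigl(\Theta^{\mathbf m},(2^b\delta_{\bO_1,\bO})_{\bO_1}\bigr)$. By \eqref{limit1}, \eqref{limit2} and \eqref{identify}, $\mathbf J_t-\mathbf I(-\val t)$ tends to $0$ pointwise.

Let $\chi$ be a finite linear combination of evaluations that vanishes on $\cE$. Then $\chi(\mathbf I(m_1))$ is a polynomial in $m_1$ that tends to $0$ along an unbounded sequence. So it is zero. A finite-dimensional space of functions is cut out by such functionals, and therefore $\mathbf I(m_1)\in\cE$ for every $m_1$. Thus some finite linear combination of the $\Phi_t$ satisfies (2) and (3). Multiplying it by the characteristic function of the integral elements gives (1) as well.
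\end{proof}

\subsection{Extracting the germ}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $A=\varnothing$ in Proposition~\ref{realize}, so that $\Theta^{\mathbf m}(\ga,\varnothing)=\mu_\ga(f)$. A nilpotent orbit meeting $\Omega_\la$ either has type $\la$ or has larger dimension than $\bO$. So \eqref{germs} gives, for small $\ga$,
\begin{equation}\label{expansion}
\Theta^{\mathbf m}(\ga,\varnothing)=2^b\,\Gamma_\bO(\ga)+\sum_{d_{\bO_1}<d_\bO}c_{\bO_1}(\mathbf m)\,\Gamma_{\bO_1}(\ga).
\end{equation}
The left side is a polynomial in $\mathbf m$ of bounded degree. Interpolating from finitely many values of $\mathbf m$, we may assume that the $c_{\bO_1}$ are polynomials, and that \eqref{expansion} holds on one neighborhood of $0$ for all $\mathbf m$.

Now let $\ga$ be any generic element, and put $\sigma=\varpi^{2N}$. Multiply $\ga$ and the roots of all the $P_i$ by $\sigma$. Since $\sigma$ is a square, this does not change $\one_\ga(a_1P_1)$. It multiplies $\xi_i$ by $\sigma^{r_i-r_{i+1}+2}$. It multiplies $\prod dP_i$ by $|\sigma|^{d_\bO}$, because $\sum_{i\geqslant1}\lfloor\deg P_i/2\rfloor=d_\bO$ by Lemma~\ref{nilpotent}. With $m_i=-N(r_i-r_{i+1}+2)$, we get for large $N$
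\[
I_N=q^{2Nd_\bO}\,\Theta^{\mathbf m}(\sigma\ga,\varnothing)
=2^b\,\Gamma_\bO(\ga)+\sum_{d_{\bO_1}<d_\bO}c_{\bO_1}(\mathbf m)\,q^{2N(d_\bO-d_{\bO_1})}\,\Gamma_{\bO_1}(\ga).
\]
This has the required form, with $c_0=2^b\,\Gamma_\bO(\ga)$.
\end{proof}

\section{Applications}

\subsection{Points of affine Springer fibers}

Let $F=\bF_q((\varpi))$, of large characteristic. Suppose that the identity component $G^\circ$ of $G$ is split. Let $\mathbf P$ be $G^\circ(\cO)$ or an Iwahori subgroup, and consider the affine Springer fiber
\[
\mathcal X_\ga=\{g\mathbf P\in G^\circ(F)/\mathbf P\mid\Ad(g^{-1})\ga\in\Lie\mathbf P\}.
\]
Let $T_\ga^\circ$ be the centralizer of $\ga$ in $G^\circ(F)$. Let $\Lambda_\ga\subset T_\ga^\circ$ be a discrete, cocompact, torsion-free subgroup. It is trivial when $\ga$ is elliptic. Groups carry the Haar measures attached to the self-dual measures on their Lie algebras. Put $\iota=2$ for even orthogonal groups, and $\iota=1$ otherwise.

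\begin{cor}\label{count}
For every generic, topologically nilpotent $\ga$,
\[
\#\bigl(\Lambda_\ga\backslash\mathcal X_\ga(\bF_q)\bigr)=\frac{\vol(\Lambda_\ga\backslash T^\circ_\ga)}{|D(\ga)|^{1/2}}
\sum_\bO\frac{\mu_\bO(\Lie\mathbf P)}{2^{b}\,\iota\vol(\mathbf P)}\;\pv\int\one_\ga(a_1P_1)\prod_i\omega_{P_i}(\xi_i)\,dP_i .
\]
Here one word is chosen for each nilpotent orbit $\bO$.
\end{cor}

\begin{proof}
On the $G^\circ(F)$-orbit of $\ga$, the measure $\mu_\ga$ is $|D(\ga)|^{1/2}$ times the quotient measure. The $G$-orbit consists of $\iota$ such orbits, and they are permuted transitively by the normalizer of $\mathbf P$. As $\Lambda_\ga$ acts freely, the left side equals
\[
\frac{\vol(\Lambda_\ga\backslash T^\circ_\ga)}{\iota\vol(\mathbf P)\,|D(\ga)|^{1/2}}\,\mu_\ga(\Lie\mathbf P).
\]
For large residue characteristic, the expansion \eqref{germs} holds for all topologically nilpotent $\ga$ when $f$ is invariant under translation by an Iwahori subalgebra. This is the homogeneity theorem of Waldspurger and DeBacker \cite{W95a}, \cite[Theorem 2.1.5]{DeB}. Now apply Theorem~\ref{main}.
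\end{proof}

The numbers $\mu_\bO(\Lie\mathbf P)$ are given by Ranga Rao's integrals \cite{Rao}. We do not evaluate them here. They do not depend on $\ga$.

\subsection{Two-row orbits and hyperelliptic curves}

Let $\fg=\mathfrak{sp}_{2n}$. Write $\Gamma_\bO^{\mathrm{st}}(P)$ for the sum of $\Gamma_\bO(\ga)$ over the orbits with characteristic polynomial $P$. All symplectic spaces of a given dimension are isometric, so the factors $\one_\ga(a_1P_1)$ add up to $1$. For $\bO$ with word $[2n-2m,a_1][2m,a_2]$ and $a=a_2/a_1$, Theorem~\ref{main} becomes
\begin{equation}\label{tworow}
2^b\,\Gamma^{\mathrm{st}}_\bO(P)=\pv\int_{\deg Q=2m}\omega_Q\bigl(aP/\dot Q^2\bigr)\,dQ .
\end{equation}

\begin{exa}\label{subregular}
Let $q$ be odd and $m=1$, so that $\bO$ is subregular. Let $P(x)=\varpi^ng(x^2/\varpi)$, where $g\in\cO[y]$ is monic with separable reduction and $g(0)$ is a unit. Write $Q=x^2-z$. Then $dQ=|z|^{-1/2}dz$, and the argument of $\omega_Q$ is $a\varpi^ng(z/\varpi)/4z$. We divide the integral according to the square class of $z$, putting $z=cy^2$ and $dQ=\frac12|c|^{1/2}dy$. Constants and $\val y$ have principal value $0$. Let $\delta$ be a nonsquare unit, and $\chi$ the quadratic character of $\bF_q$.

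For $c=1$ and $c=\delta$, the valuation of $\varpi^ng(cy^2/\varpi)$ is $n\min(1,2\val y)$. This gives the first two terms below. For $c=u\varpi$ with $u\in\{1,\delta\}$, we need the symbol $(u\varpi,g(uy^2))$. It equals $\chi(u)^n$ for $y\notin\cO$. Its average over a residue class of $\cO$ is $\chi(g(uy^2))$, where $\chi(0)=0$. So \eqref{tworow} equals
\[
-\frac{n(q+1)}{2q^2}+(\delta,a)\frac{((-1)^n-1)(q+1)}{4q^2}
+\sum_{u\in\{1,\delta\}}\frac{(u\varpi,-a\varpi^n)}{2q^2}\Bigl(\sum_{y\in\bF_q}\chi(g(uy^2))-q\chi(u)^n\Bigr).
\]
The inner sums count points on the curves $w^2=g(uy^2)$, as in \cite{Ha2}. For $n=3$, which is the setting of Bernstein and Kazhdan, these curves cover the elliptic curve $w^2=g(y)$.

For $n=1$, the zero orbit has word $[0,1][2,1]$ and $b=1$. The formula gives $\Gamma_0^{\mathrm{st}}=-(q+1)/q^2$. This agrees with a direct computation. On $\mathfrak{sl}_2(\cO)$, the map $-\det$ has density $1-q^{-2}$ at a uniformizer and density $1+q^{-1}$ at a nonzero square, and the difference is $-(q+1)/q^2$.
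\end{exa}

\appendix

\section{Proof of Lemma~\ref{uniform}}

Let $\mathbf n_t$ be the image of the measure $\beta_t\,dS$ under the map $S\to\fg\times V$ given by $(X,u)$. By Lemma~\ref{liouville}(1), it suffices to find $\Phi_t$ such that, over the integral elements, $\Phi_t\,dX\,dv$ is an average of images of $\mathbf n_t$ under maps $(X,v)\mapsto g\cdot(X,R(X)v)$, with $g\in G$ and $R\in1+\varpi\cO[x]$.

\medskip
\noindent\emph{Case $r=0$.} The map $S\to\fg\times V$ is a bijection with constant Jacobian, and it commutes with translations of $X'$. So $\mathbf n_t$ itself has a density in a fixed $\cS_\Lambda$.

\medskip
\noindent\emph{Case $r=1$.} Here $S=\fg$. For $|t|\geqslant1$ the functions $\beta_t$ are invariant under one $K$-stable lattice $\Lambda$. Average $\mathbf n_t$ over $K$ and over scalars in $1+\varpi\cO$. Since $\pair{u,u}\neq0$, these sweep out a neighborhood of $u$ submersively. The average has a density in $\cS_\Lambda$.

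\medskip
\noindent\emph{Case $r\geqslant2$.} Let $h$ be the cocharacter of the triple of $e$. For large $\tau\in\varpi^{\mathbb Z}$, put $t=\tau^{r-1}$ and $\zeta=\tau^2$. The element $h(\tau)$ sends $e$ to $\zeta e$ and $u$ to $u/t$. It contracts $\fs$ and fixes $\fg'$.

On the integral part of the support of $\beta_t$, the polynomial $P_\alpha$ is the quotient of $P$ by $P'$. So $\alpha$ is bounded there, independently of $t$. Fix a lattice $\fs_0\subset\fs$, and put $\beta_0=\one_{\fs_0}\otimes\beta$, a function on $S_0:=\fs\oplus(u\wedge V')\oplus\fg'$. For large $\tau$, and over the integral elements, $h(\tau)\mathbf n_t$ is then a multiple of the image of $\beta_0(Y)\,dY$ under $Y\mapsto(\zeta e+Y,u/t)$.

Let $\mathfrak m=\fg(U)\oplus(U\wedge V')$, and let $\mathcal P$ be the space of even polynomials of degree less than $r$. Let $\mathbf c(Z)=(1+Z/2)(1-Z/2)^{-1}$ be the Cayley transform. For $(Z,R,Y)\in\mathfrak m\times\mathcal P\times S_0$, put $g=\mathbf c(Z/\zeta)$, $X=\zeta e+Y$, and
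\[
\Psi_\zeta(Z,R,Y):=\Bigl(\Ad(g)X-\zeta e,\ \ \zeta\bigl(g\,(1+\zeta^{-1}R(X/\zeta))\,u-u\bigr)\Bigr)\in\fg\times V .
\]
This is analytic in $\zeta^{-1}$ at $0$, where it equals the linear map
\[
\Psi_\infty(Z,R,Y)=\bigl([Z,e]+Y,\ Zu+R(e)u\bigr).
\]
We check that $\Psi_\infty$ is bijective. The dimensions agree. If $[Z,e]+Y=0$, then $Y=0$ and $Z=R_1(e)+e^{r-1}u\wedge w$, with $R_1$ odd of degree less than $r$. Then $Zu+R(e)u=(R_1+R)(e)u-aw$. This vanishes only if $R_1$, $R$ and $w$ do.

Let $\Phi_0$ be the product of $\beta_0$ with the characteristic functions of lattices in $\mathfrak m$ and $\mathcal P$. Choose a lattice containing the support of $\Phi_0$. For large $\zeta$, the map $\Psi_\infty^{-1}\Psi_\zeta$ is a measure-preserving bijection of this lattice, congruent to the identity modulo a lattice of periods of $\Phi_0$. So the image of the measure $\Phi_0$ under $\Psi_\zeta$ has density proportional to $\Phi_0\circ\Psi_\infty^{-1}$, independently of $\zeta$. Therefore a suitable constant multiple of
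\[
(X,v)\longmapsto(\Phi_0\circ\Psi_\infty^{-1})\bigl(X-\zeta e,\ \zeta(tv-u)\bigr)
\]
is the required average. It is invariant in $X$ under a lattice that does not depend on $t$. \qed

\section{Proof of Lemma~\ref{descent}}

If $H=GL(W)$, we may assume that $\eta\neq0$, and we let $\fh_\eta=\{Z\mid\eta Z=0\}$. If $H=G$, put $\fh_\eta=\fh$.

\medskip
\noindent\textbf{Step 1.} For each nilpotent $Y\in\fh$, there is a parabolic subalgebra whose nilradical $\fn$ satisfies $Y\in\fn\subset[\fh_\eta,Y]$.

For $H=G$, take the Jacobson--Morozov parabolic. For $GL(W)$, we pass to the dual space and replace $\eta$ by a vector $v$. The orthogonal complement of $[\fh_v,Y]$ for the trace form consists of the $Z$ with $\im[Y,Z]\subset Fv$. So we need a flag that is stable under all such $Z$, and on whose graded pieces $Y$ acts by zero. We use the classical argument for commutators of rank one (compare \cite{Gur}). If $v\in\im Y$, then $\im Y$ is stable under every such $Z$, and we apply induction to $\im Y$. If $v\notin\im Y$, then $\ker Y$ is stable under every such $Z$, and we apply induction to $W/\ker Y$.

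\medskip
\noindent\textbf{Step 2.} Fix $(Y,\eta)$ with $Y$ nilpotent and $\|Y\|=1$. Choose a cocharacter that splits the flag of Step~1 compatibly with $L$ and has positive weights on $\fn$. Let $g$ be its value at a high power of $\varpi$. Then $\|\Ad(g)Y\|<1$, and $\Ad(g)^{-1}\Lambda\subset\Lambda+M$ for some lattice $M\subset\fn$. Choose $Z_1,\dots,Z_m\in\fh_\eta$ such that the $[Z_i,Y]$ represent $(\Lambda+M)/\Lambda$.

Let $X=\zeta Y_1$, with $\zeta$ large and $Y_1$ close to $Y$. The Cayley transforms $k_i=\mathbf c(Z_i/\zeta)$ lie in $K$, fix $\eta$, and satisfy $\Ad(k_i)X\in X+[Z_i,Y]+\Lambda$. Hence
\[
\sum_ik_i\cdot\one_{X+\Lambda}=\one_{X+M+\Lambda}.
\]
The translate of this function by $g$ is $\Lambda$-invariant. It is supported on elements of norm less than $|\zeta|=\|X\|$, once $\zeta$ is large. If $\eta$ is replaced by a nearby form $\eta_1$, we conjugate the $Z_i$ into $\fh_{\eta_1}$ by an element close to $1$. This does not change the classes $[Z_i,Y]+\Lambda$.

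\medskip
\noindent\textbf{Step 3.} The pairs $(Y,\eta)$ with $Y$ nilpotent of norm $1$ and $\eta$ primitive form a compact set. So finitely many of the neighborhoods from Step~2 cover it. If $X$ is integral and $|\zeta|=\|X\|$ is large, then the characteristic polynomial of $X/\zeta$ is close to a power of $x$. Hence $X/\zeta$ is close to a nilpotent element of norm $1$, and Step~2 applies. \qed

\end{document}
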